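\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{reminder}[theorem]{Reminder}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand{\be}{\begin{enumerate}[\upshape (i)]}
\newcommand{\ee}{\end{enumerate}}
\newcommand{\ct}{\mathscr T}
\newcommand{\cs}{\mathscr S}
\newcommand{\ci}{\mathscr I}
\newcommand{\co}{\mathscr O}
\newcommand{\ce}{\mathscr E}
\newcommand{\cm}{\mathscr M}
\newcommand{\D}{\mathbf D}
\newcommand{\Dqc}{\mathbf D_{\mathbf{qc}}}
\newcommand{\dcoh}{\mathbf D^b_{\mathrm{coh}}}
\newcommand{\dperf}{\mathbf D^{\mathrm{perf}}}
\newcommand{\pp}{\mathbb P}
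\newcommand{\zz}{\mathbb Z}
\newcommand{\la}{\longrightarrow}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\gen}[2]{\langle#1\rangle_{#2}}
\newcommand{\ogen}[2]{\overline{\langle#1\rangle}_{#2}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Coprod}{Coprod}

\begin{document}

\title[Strong generators without separatedness]{Strong generators without separatedness, for schemes, algebraic spaces and stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the separatedness hypothesis from the strong generation theorems of Neeman and of Aoki, and we determine which algebraic stacks have strong generators.

If $X$ is a quasicompact, quasiseparated algebraic space, then $\dperf(X)$ has a strong generator if and only if $X$ has an \'etale cover by the spectrum of a ring of finite weak global dimension. If $X$ is a stack with separated diagonal and affine stabilizers, of finite type over a quasiexcellent base of finite dimension, then $\dcoh(X)$ has a strong generator if and only if the stabilizers are finite. They need not be linearly reductive.

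The method is Neeman's approximability. The new geometric ingredient is a weak Chow lemma, which lets us control every open substack from a projective space.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Bondal and Van den Bergh introduced strong generators for the sake of a representability theorem. Since then one has wanted to know which of the triangulated categories of algebraic geometry have one. For separated schemes there are by now excellent answers. This article treats the schemes that are not separated, and with them algebraic spaces and stacks. We begin with the notation, which follows \cite{N18}.

\begin{reminder}\label{R0.1}
Let $\ct$ be a triangulated category with coproducts. For classes of objects $\cm,\cm'$, the class $\cm\star\cm'$ consists of the $y$ that fit in a triangle $x\to y\to z$ with $x\in\cm$ and $z\in\cm'$. Let $G$ be an object and $[a,b]$ an interval, possibly infinite.
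\be
\item $\Coprod_1(G[a,b])$ is the class of coproducts of objects $\Sigma^{-i}G$ with $a\leq i\leq b$, and $\Coprod_{n+1}=\Coprod_1\star\Coprod_n$.
\item $\ogen Gn^{[a,b]}$ is the class of direct summands of objects of $\Coprod_n(G[a,b])$. If only finite coproducts are allowed we write $\gen Gn^{[a,b]}$. The superscript is omitted when the interval is all of $\zz$.
\item $G$ is a \emph{strong generator} of a thick subcategory $\cs\subset\ct$ if $\cs=\gen Gn$ for some $n$.
\ee
\end{reminder}

As in \cite{LMB}, a \emph{stack} is an algebraic stack whose diagonal is quasicompact and separated. For schemes and algebraic spaces this just says quasiseparated. An algebraic space is \emph{quasiexcellent} if the affine schemes \'etale over it are. Here are the two main results.

\begin{theorem}\label{TA}
Let $X$ be a quasicompact, quasiseparated algebraic space, and let $\Spec R\to X$ be an \'etale surjection. Then $\dperf(X)$ has a strong generator if and only if $R$ has finite weak global dimension.

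For noetherian $X$ this means that $X$ is regular and of finite Krull dimension.
\end{theorem}

\begin{theorem}\label{TB}
Let $S$ be a noetherian, quasiexcellent algebraic space of finite Krull dimension. Let $X$ be a stack of finite type over $S$, with affine stabilizers. The following are equivalent.
\be
\item The category $\dcoh(X)$ has a strong generator.
\item Every stabilizer of $X$ is finite.
\item There are an object $G\in\dcoh(X)$ and an integer $N$ with $\Dqc(X)=\ogen GN$.
\ee
\end{theorem}

\begin{example}
The case $X=S$ of Theorem~\ref{TB} says that $\dcoh(S)$ is strongly generated for every noetherian, quasiexcellent scheme or algebraic space of finite dimension. The theorem also applies to the stack $\overline{\mathscr M}_{g,n}$ of stable curves over $\zz$ or $\mathbb F_p$, whose stabilizers may be wild. Finally, let a linear algebraic group $H$ act on a scheme $Y$ of finite type over a field. Then $\dcoh([Y/H])$ has a strong generator exactly when all the stabilizers are finite, whether or not the action is proper.
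\end{example}

\begin{remark}
We review the earlier work. Bondal and Van den Bergh \cite[Theorem~3.1.4]{BV} proved $\dperf(X)$ strongly generated when $X$ is smooth and separated over a field, and conjectured that regularity is what matters. Rouquier \cite[Theorem~7.38]{Rou} proved $\dcoh(X)$ strongly generated when $X$ is separated and of finite type over a perfect field.

For separated schemes Theorem~\ref{TA} is due to Neeman \cite[Theorem~0.5]{N21}; see Stevenson \cite{Ste} for why the weak dimension is the right one for non-noetherian rings. For separated schemes Theorem~\ref{TB} is due to Aoki \cite{Aoki}, after important cases in \cite{N21}. We use Aoki's theorem and do not reprove it.

Less is known beyond separated schemes. Jatoba \cite{Jat} extended Neeman's theorem to the schemes that admit a separator. De Deyn, Lank and Manali Rahul \cite{DLM} obtained strong generators on stacks that have finite diagonal and are concentrated, hence are separated and tame. See also Lank and Peng \cite{LP} for the approach through the diagonal. For regular stacks with quasifinite diagonal, Lank \cite{La1} showed that one perfect complex generates $\Dqc(X)$.

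To our knowledge Theorem~\ref{TA} was open even for general smooth schemes of finite type over $\mathbb C$, and Theorem~\ref{TB} was open both for non-separated schemes and for wild stacks.
\end{remark}

\begin{remark}
The obstacle is easy to name. If $X$ is not separated then the diagonal is not a coherent kernel, and no proper cover of $X$ is separated. The usual ways of reaching a projective variety are therefore closed.

Our way around is to ask for less. After a modification, $X$ has a \emph{quasifinite} map $\pi$ to a projective space, which is generally neither separated nor flat. Now let $U$ be open in the modification. Over the strata of a suitable stratification of projective space, $U$ is both open and closed. It follows that the direct image of $\co_U$ is finitely built from direct summands of complexes pulled back by $\pi$. This is Proposition~\ref{P2.3}, and it allows us to pass from local to global.
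\end{remark}

The rest of the argument follows the central idea of Neeman's \cite{N18}: one measures, against a $t$-structure, how much effort it takes to approximate an object by a generator. We use this idea three times. It converts (iii) of Theorem~\ref{TB} into (i). It detects stabilizers of positive dimension. And it exchanges a coherent generator for a perfect one, through the following statement.

\begin{theorem}\label{TC}
Let $X$ be a quasicompact, quasiseparated algebraic space, and let $P$ be a compact generator of $\ct=\Dqc(X)$. Give $\ct$ the standard $t$-structure. For each $m>0$ there is an $A>0$ such that every $F\in\ct^{\leq0}$ fits in a triangle $E\to F\to D$ with
\[
E\in\ogen PA^{[-A,A]},\qquad D\in\ct^{\leq-m}.
\]
In particular $\Dqc(X)$ is approximable in the sense of \cite{N18}.
\end{theorem}

\begin{remark}
For separated schemes this is \cite[Example~4.6]{N18}, and \cite[Remark~4.7]{N18} leaves the other schemes open. Weak approximability, which puts no bound on the number of extensions, is in \cite[Theorem~3.2]{N24} for schemes; see also \cite{La2}. For us the bound is the whole point.

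Some further debts should be recorded. The route from coherent generators over $\zz$, through approximability, to perfect complexes is the one Neeman took in \cite{N21}. The calculus of idempotents is that of Balmer and Favi \cite{BF}, and Lemma~\ref{L2.4} is a variant of the classical construction of Chow forms. The reduction to a central simple algebra in Proposition~\ref{P3.1} is in the spirit of \cite{ELS}. We claim no novelty for that proposition, and prove it because we need a precise form.
\end{remark}

\section{Basics}

This section collects the results we quote and draws some formal consequences.

\begin{reminder}\label{R1.1}
Let $\ct$ be a triangulated category with coproducts. One has $\ogen GM\star\ogen GN\subset\ogen G{M+N}$, and $G'\in\ogen GM$ implies $\ogen{G'}N\subset\ogen G{MN}$. An exact functor $\Phi$ respecting coproducts takes $\ogen GN$ into $\ogen{\Phi G}N$. We use these facts silently. We also need two others.
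\be
\item Suppose $\ct$ has a $t$-structure with $\ct^{\geq0}$ closed under coproducts. Let $G\in\ct^b$ and $N>0$. By \cite[Lemmas~9.2 and 9.4]{N18} there is an integer $M$ with
\[
\ct^{\leq0}\cap\gen GN\ \subset\ \gen GN^{(-\infty,M]},
\]
and such that, if $\ct=\ogen GN$, then
\[
\ct^{\leq0}\subset\ogen GN^{(-\infty,M]},\qquad
\ct^{\geq a}\cap\ct^{\leq b}\subset\ogen GN^{[a-M,b+M]}.
\]
\item Let $\cs\subset\ct$ be a triangulated subcategory containing $G$. Suppose that every map from an object of $\cs$ to an object of $\Coprod_1(G[a,b])$ factors through a finite subcoproduct. Then $\cs\cap\ogen GN^{[a,b]}\subset\gen GN$. This follows by induction on $N$ from \cite[Lemma~1.6 and Remark~1.7]{N21}. For compact objects it is \cite[Proposition~2.2.4]{BV}.
\ee
\end{reminder}

\begin{reminder}\label{R1.2}
Tensor products, pullbacks and direct images are derived unless we say otherwise. We need the following about a noetherian stack $X$.
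\be
\item If $f:Y\to X$ is representable and of finite type, then $f_*$ respects coproducts, has finite cohomological amplitude, and satisfies the projection formula and Tor-independent base change \cite[Theorem~2.6, Corollaries~4.12 and 4.13]{HR17}. The same holds for morphisms of quasicompact, quasiseparated algebraic spaces. If $f:Y\to X$ is representable and proper then $f_*$ preserves $\dcoh$.
\item A quasicoherent sheaf is the union of its coherent subsheaves, and coherent sheaves extend from open substacks \cite[15.4 and 15.5]{LMB}.
\item A representable, separated, quasifinite morphism to $X$ is an open immersion followed by a finite morphism \cite[16.5]{LMB}.
\item Suppose the stabilizers of $X$ are finite. By \cite[Theorem~4.1 and Proposition~3.1]{HR18} there are morphisms
\[
V\stackrel v\la W\stackrel w\la X
\]
with $V$ an affine scheme, $v$ finite, flat and surjective, and $w$ representable, separated, \'etale and of finite type. Moreover there are open substacks $\emptyset=U_0\subset\cdots\subset U_r=X$ such that $w$ has a section over each $(U_i-U_{i-1})_{\mathrm{red}}$.
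\ee
\end{reminder}

\begin{notation}
For an open immersion $j:U\to X$ put $e_U=j_*\co_U$. For a closed subset $Z\subset X$ let $\gamma_Z$ be the fiber of $\co_X\to e_{X-Z}$. Then $e_U\otimes M=j_*j^*M$, while $\gamma_Z\otimes-$ is local cohomology along $Z$. For any morphism $f$ we have
\[
f^*e_U=e_{f^{-1}U},\qquad e_U\otimes e_{U'}=e_{U\cap U'},\qquad
\gamma_Z\otimes\gamma_{Z'}=\gamma_{Z\cap Z'}.
\]
\end{notation}

\begin{lemma}\label{L1.4}
In Reminder~\ref{R1.2}(iv), the object $\co_X$ lies in the thick subcategory generated by the $w_*e_{W'}$, with $W'\subset W$ open.
\end{lemma}

\begin{proof}
Put $Z_i=(U_i-U_{i-1})_{\mathrm{red}}$. As $w$ is separated and \'etale, its section over $Z_i$ is open and closed in $w^{-1}Z_i$. Deleting the rest of $w^{-1}Z_i$ from $w^{-1}U_i$ leaves an open $W_i$ such that $W_i\to U_i$ is an isomorphism over $Z_i$. Put $W_i'=W_i\cap w^{-1}U_{i-1}$.

By \'etale excision the maps $e_{U_i}\to e_{U_{i-1}}$ and $w_*e_{W_i}\to w_*e_{W_i'}$ have isomorphic fibers. (This may be checked on a smooth cover of $X$, where it is \cite[Tag~08GG]{SP}.) Now induct on $i$, starting with $e_{U_0}=0$ and ending with $e_{U_r}=\co_X$.
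\end{proof}

\begin{defin}
Let $X$ be a noetherian stack. A class of objects of $\Dqc(X)$ is \emph{controlled} if it lies in $\ogen GN$ for some $G\in\dcoh(X)$ and some $N$. The stack is \emph{good} if all of $\Dqc(X)$ is controlled. For a noetherian ring $\Lambda$ we use the same words, with $G$ a bounded complex of finite $\Lambda$-modules.

We write $\ci(X)$ for the class of $E\in\Dqc(X)$ such that $\{E\otimes M\mid M\in\Dqc(X)\}$ is controlled.
\end{defin}

Replacing $G$ by the sum of its cohomology sheaves, we may always take $G$ to be a coherent sheaf. The class $\ci(X)$ is a thick subcategory, and $X$ is good if and only if $\co_X\in\ci(X)$.

\begin{reminder}\label{R1.6}
Aoki \cite[Theorem~5.1]{Aoki} proved that every separated, noetherian, quasiexcellent scheme of finite Krull dimension is good.
\end{reminder}

\begin{lemma}\label{L1.7}
Let $f:Y\to X$ be a representable morphism of finite type between noetherian stacks, with $Y$ good. Suppose that $f_*G$ is controlled for each coherent sheaf $G$ on $Y$, as happens when $f$ is proper. Then $f_*\Dqc(Y)\subset\ci(X)$.
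\end{lemma}

\begin{proof}
Write $\Dqc(Y)=\ogen GN$ with $G$ a coherent sheaf. Then $f_*\Dqc(Y)\subset\ogen{f_*G}N$ is controlled, and it contains every $(f_*E)\otimes M=f_*(E\otimes f^*M)$.
\end{proof}

\begin{lemma}\label{L1.8}
Let $X$ be a noetherian stack. If $\Dqc(X)=\ogen GN$ with $G\in\dcoh(X)$, then $\dcoh(X)=\gen GN$.
\end{lemma}

\begin{proof}
For $B\in\dcoh(X)$, the functor $\Hom(B,-)$ respects coproducts that are uniformly bounded below. Indeed the sheaves $\mathscr Ext^q(B,-)$ do, as one checks locally. The groups $H^p(X,-)$ respect coproducts of quasicoherent sheaves \cite[Lemma~1.2]{HR17}, and the local-to-global spectral sequence gives the claim.

By Reminder~\ref{R1.1}(i), any object of $\dcoh(X)$ lies in $\ogen GN^{[a,b]}$ for some finite interval $[a,b]$. Now apply Reminder~\ref{R1.1}(ii) with $\cs=\dcoh(X)$.
\end{proof}

\section{Open substacks, seen from projective space}

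In this section $k$ is a noetherian ring, and all stacks are of finite type over $k$.

\begin{defin}
A $k$-morphism $\pi:X\to\pp^m_k$ is \emph{quasifinite} if there is a flat surjection of finite type $V\to X$, with $V$ a scheme, such that $V\to\pp^m_k$ is quasifinite.
\end{defin}

If $\pi$ is quasifinite and $g:Y\to X$ is finite, then $\pi g$ is quasifinite. Also, \emph{the fibers of $\pi$ contain no proper specializations}. To see this, lift a specialization within a fiber to $V$, which is possible because $V\to X$ is flat and surjective. The two lifted points lie in one fiber of a quasifinite morphism of schemes, and so they coincide.

\begin{lemma}\label{L2.2}
Put $P=\bigoplus_{i=0}^m\co(-i)$ on $\pp^m_k$. For every open $V\subset\pp^m_k$ there is an $N$ with $e_V\in\ogen PN$.
\end{lemma}

\begin{proof}
Beilinson's resolution of the diagonal \cite{Bei} makes $e_V$ an iterated extension of shifts of the objects $\co(-i)\otimes_k\RG(V,\Omega^i(i))$, for $0\leq i\leq m$. Compute $\RG(V,\Omega^i(i))$ by the \v Cech complex of a finite affine cover. Its terms are countably presented flat $k$-modules, and these have projective dimension at most one \cite{Laz}. Hence $\RG(V,\Omega^i(i))$ is quasi-isomorphic to a bounded complex of projective $k$-modules.
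\end{proof}

\begin{prop}\label{P2.3}
Suppose the stack $X$ has a quasifinite morphism $\pi:X\to\pp^m_k$, and let $U\subset X$ be open. Then $e_U\in\ogen PN$ for some perfect complex $P$ on $X$ and some $N$.
\end{prop}

\begin{proof}
Let $\ce\subset\Dqc(X)$ be the thick subcategory generated by the $\pi^*e_V$, with $V\subset\pp^m_k$ open. By Lemma~\ref{L2.2} it suffices to prove $e_U\in\ce$. We show by noetherian induction that
\[
e_U\otimes\pi^*\gamma_Z\in\ce\qquad\text{for every closed }Z\subset\pp^m_k.
\]
The case $Z=\emptyset$ is trivial, and the case $Z=\pp^m_k$ is what we want.

Let $\eta$ be a generic point of $Z$. Put $Y=\pi^{-1}Z$, and consider the closed set $B=\overline{U\cap Y}-U$. We claim that $\eta\notin\overline{\pi(B)}$. Otherwise $\eta$ is a specialization of $\pi(x)$ for some generic point $x$ of $B$. In turn $x$ is a specialization of some $u\in U\cap Y$. Both $\pi(u)$ and $\pi(x)$ are points of $Z$ specializing to $\eta$, so both equal $\eta$. As $\pi$ is quasifinite we get $u=x$. This is absurd, since $x\notin U$.

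Let $V$ be the complement of $\overline{\pi(B)}$, and let $\iota:X_V=\pi^{-1}V\to X$ be the inclusion. The set $Y\cap X_V$ is the disjoint union of
\[
Y_1=Y\cap U\cap X_V\qquad\text{and}\qquad Y_2=(Y-U)\cap X_V,
\]
and both are closed in $X_V$. Now consider the triangle
\[
\gamma_{Z-V}\la\gamma_Z\la\gamma_Z\otimes e_V .
\]
Since $\eta\in V$, induction gives $e_U\otimes\pi^*\gamma_{Z-V}\in\ce$. It remains to treat the third term.

The object $\pi^*(\gamma_Z\otimes e_V)$ is the fiber of $\pi^*e_V\to\pi^*e_{V-Z}$, so it belongs to $\ce$. It is also equal to $\iota_*C$, where $C=\iota^*\pi^*\gamma_Z$ is supported on $Y_1\sqcup Y_2$. Put $C_i=\gamma_{Y_i}\otimes C$. The map $C_1\oplus C_2\to C$ is an isomorphism on each of the open sets $X_V-Y_1$ and $X_V-Y_2$, and these cover $X_V$.

The complex $C_1$ is supported on a closed subset of $X_V$ lying inside $U$, so tensoring with $\iota^*e_U$ leaves it unchanged. The complex $C_2$ vanishes on $U$, so tensoring with $\iota^*e_U$ kills it. Therefore
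\[
e_U\otimes\iota_*C\ \cong\ \iota_*C_1 .
\]
This is a direct summand of $\iota_*C\in\ce$, and the induction is complete.
\end{proof}

Next we show that the hypothesis of Proposition~\ref{P2.3} can be achieved by a modification.

\begin{lemma}\label{L2.4}
Let $X$ be an integral stack with finite stabilizers. There is a closed substack $X'\subset X\times_k\pp^m_k$, for some $m$, such that $f:X'\to X$ is an isomorphism over a dense open substack and $\pi:X'\to\pp^m_k$ is quasifinite.
\end{lemma}

\begin{proof}
Reminder~\ref{R1.2}(iv) provides a surjection $q:V\to X$ which is flat, separated and quasifinite, with $V$ affine. Choose a closed immersion $V\subset\mathbb A^n_k$, with coordinates $t_1,\dots,t_n$. Over some dense open $U\subset X$ the map $q$ is finite and locally free, of rank $d\geq1$. With indeterminates $u_0,\dots,u_n$, form the norm
\[
\Phi=\mathrm{Nm}_q\big(u_0+t_1u_1+\cdots+t_nu_n\big)\ \in\ \Gamma(U,\co_U)[u_0,\dots,u_n].
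\]
It is homogeneous of degree $d$, and the coefficient of $u_0^d$ is $1$. Hence it defines a morphism from $U$ to the projective space $\pp^m_k$ of forms of degree $d$. Let $X'$ be the closure of the graph in $X\times_k\pp^m_k$, with the reduced structure. Then $f$ is an isomorphism over $U$.

Put $V'=V\times_XX'$, a closed subscheme of $\mathbb A^n_k\times_k\pp^m_k$. It is flat and surjective over $X'$, so the preimage of $U$ is dense in it. On that preimage the Cayley--Hamilton theorem gives
\[
\Phi\big(-t_1u_1-\cdots-t_nu_n,\ u_1,\dots,u_n\big)=0 .
\]
This is a closed condition on the point $(t,\Phi)\in\mathbb A^n_k\times_k\pp^m_k$, and so it holds at every point of $V'$. It says that $u_0+\sum t_iu_i$ divides $\Phi$. A nonzero form of degree $d$ over a field has at most $d$ such factors. Thus $V'\to\pp^m_k$ is quasifinite.
\end{proof}

\section{Stacks with a finite flat affine cover}

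For the next two sections $k$ is a noetherian, quasiexcellent ring of finite Krull dimension. Here we deal with the local problem, which is where wild stabilizers make themselves felt. They prevent descent from a finite cover, and we pass to a noncommutative ring instead.

\begin{prop}\label{P3.1}
Let $R$ be a commutative $k$-algebra of finite type, and let $\Lambda$ be an associative $R$-algebra, finite as an $R$-module. Then $\Lambda$ is good.
\end{prop}

\begin{proof}
By noetherian induction we may assume that $\Lambda\neq0$, and that $\Lambda/I$ is good for each nonzero two-sided ideal $I$. The image of $\D(\Lambda/I)$ in $\D(\Lambda)$ is then controlled. Suppose $IJ=0$ for nonzero ideals $I,J$. Any complex $M$ of right modules is an extension of $M/MI$ by $MI$, and these are complexes over $\Lambda/I$ and $\Lambda/J$. In this case we are done.

We may therefore assume $\Lambda$ prime. Its center $C$ is a domain, finite over $R$, and $\Lambda$ is torsion-free over $C$. Let $K$ be the fraction field of $C$. The algebra $\Lambda_K$ is prime and finite-dimensional, with center $K$. Hence it is central simple, and $\Lambda_K$ is a direct summand of the bimodule $\Lambda_K\otimes_K\Lambda_K$.

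Choose a projective birational morphism $Y\to\Spec C$, with $Y$ integral, such that the ordinary pullback of $\Lambda$, modulo torsion, is a vector bundle $\Lambda'$. For example, take the closure of the generic point in the Grassmannian of quotients of $\Lambda$ of rank $\dim_K\Lambda_K$. The ring $\Lambda$ acts on $\Lambda'$ on both sides. Fix a finite affine cover of $Y$ and use its \v Cech complexes to compute $\RG$. The functor
\[
\Psi:\Dqc(Y)\la\D(\Lambda),\qquad \Psi(E)=\RG(Y,E\otimes_{\co_Y}\Lambda')
\]
respects coproducts. Because $\Lambda'$ is a vector bundle and $Y$ is proper over $C$, it takes $\dcoh(Y)$ to bounded complexes with finite cohomology. By Reminder~\ref{R1.6} the image of $\Psi$ is controlled.

Put $\Lambda^e=\Lambda^{\mathrm{op}}\otimes_C\Lambda$, with the ordinary tensor product, and put $B=\RG(Y,\Lambda'\otimes_{\co_Y}\Lambda')$. This is a bounded complex of $\Lambda^e$-modules with finite cohomology, and $B\otimes_CK\cong\Lambda_K\otimes_K\Lambda_K$. Morphisms between such complexes commute with localization. Clearing denominators, we find a nonzero $c\in C$ such that $c:\Lambda\to\Lambda$ factors through $B$ in $\D(\Lambda^e)$.

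In the Verdier quotient by the thick subcategory generated by $B$ and $\Lambda/c\Lambda$, the map $c:\Lambda\to\Lambda$ is both zero and invertible. Hence $\Lambda\in\gen{B\oplus\Lambda/c\Lambda}r$ for some $r$. Now let $M$ be any K-flat complex of right $\Lambda$-modules. Applying the exact functor $M\otimes_\Lambda-:\D(\Lambda^e)\to\D(\Lambda)$ gives
\[
M\in\big\langle\,\Psi(M\otimes_\Lambda\Lambda')\ \oplus\ (M\otimes_\Lambda\Lambda/c\Lambda)\,\big\rangle_r .
\]
As $M$ varies, each of the two summands ranges over a controlled class, and $r$ does not change.
\end{proof}

\begin{lemma}\label{L3.2}
Let $W$ be a stack of finite type over $k$, admitting a finite flat surjection $v:V\to W$ with $V$ affine. Then $W$ is good.
\end{lemma}

\begin{proof}
Let $Q$ be the dual of the vector bundle $v_*\co_V$. The projection formula gives
\[
\mathbf R\Hom(Q,M)\cong\RG(V,v^*M),
\]
and this functor of $M$ is conservative, $t$-exact and respects coproducts. Thus $Q$ is a compact generator, and its derived endomorphism ring $\Lambda$ is concentrated in degree zero. Morita theory \cite[Theorem~7.1.2.1]{HA} makes the functor an equivalence $\Dqc(W)\cong\D(\Lambda)$.

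Put $R=\Gamma(W,\co_W)$. The ring $\co(V)$ is integral over $R$ by \cite[Tag~03BJ]{SP}. Being of finite type over $k$, it is finite over $R$, and $R$ is of finite type over $k$ by the Artin--Tate lemma. Hence $\Lambda\cong\Gamma(V,v^*Q)$ is a finite $R$-algebra.

A quasicoherent sheaf $M$ is coherent if and only if $\Gamma(V,v^*M)$ is finite over $R$, that is, finite over $\Lambda$. So the equivalence matches $\dcoh(W)$ with the bounded complexes of finite $\Lambda$-modules, and Proposition~\ref{P3.1} applies.
\end{proof}

\section{Stacks of finite type over a ring}

We now combine the last two sections.

\begin{lemma}\label{L4.1}
Let $X$ be a stack of finite type over $k$ with finite stabilizers. If there is a quasifinite morphism $X\to\pp^m_k$, then $X$ is good.
\end{lemma}

\begin{proof}
Take $w:W\to X$ as in Reminder~\ref{R1.2}(iv). The stack $W$ is good by Lemma~\ref{L3.2}. Factor $w$ as an open immersion $W\subset\overline W$ followed by a finite morphism $g:\overline W\to X$. Then $\overline W$ is quasifinite over $\pp^m_k$. Proposition~\ref{P2.3} gives a perfect complex $P$ on $\overline W$ with $e_W\in\ogen PN$.

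Let $G$ be a coherent sheaf on $W$, and extend it to a coherent sheaf $\overline G$ on $\overline W$. We have
\[
w_*G\ =\ g_*\big(e_W\otimes\overline G\big)\ \in\ \ogen{g_*(P\otimes\overline G)}N .
\]
Since $P$ is perfect and $g$ is finite, $g_*(P\otimes\overline G)$ lies in $\dcoh(X)$. Lemma~\ref{L1.7} now gives $w_*\Dqc(W)\subset\ci(X)$, and Lemma~\ref{L1.4} gives $\co_X\in\ci(X)$.
\end{proof}

\begin{theorem}\label{T4.2}
Every stack $X$ of finite type over $k$ with finite stabilizers is good.
\end{theorem}

\begin{proof}
By noetherian induction we may assume that $X$ is nonempty and that all closed substacks other than $X$ are good. By Lemma~\ref{L1.7}, the class $\ci(X)$ contains every coherent sheaf annihilated by a nonzero ideal.

If $X$ is not integral there are nonzero coherent ideals $I,J$ with $IJ=0$. Then $I$ and $\co_X/I$ lie in $\ci(X)$, and so does $\co_X$.

If $X$ is integral, choose $f:X'\to X$ as in Lemma~\ref{L2.4}. The stack $X'$ has finite stabilizers, so it is good by Lemma~\ref{L4.1}. As $f$ is representable and proper, $f_*\co_{X'}\in\ci(X)$. The cone of $\co_X\to f_*\co_{X'}$ lies in $\dcoh(X)$ and vanishes on a dense open substack. Each of its cohomology sheaves is therefore annihilated by a nonzero ideal, and the cone lies in $\ci(X)$. Hence so does $\co_X$.
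\end{proof}

\section{The approximability of algebraic spaces}\label{S5}

In this section $X$ is a quasicompact, quasiseparated algebraic space, and $\ct=\Dqc(X)$ carries the standard $t$-structure.

\begin{reminder}\label{R5.1}
We quote the following from \cite{SP}.
\be
\item The compact objects of $\ct$ are the perfect complexes, and $\ct$ has a single compact generator (Tags 09M8 and 09IY).
\item If $X$ is noetherian and $G\in\dcoh(X)$, then for each $m$ there is a map $P'\to G$, with $P'$ perfect, whose cone lies in $\ct^{\leq-m}$ (Tag 08HP).
\item There is an affine morphism $g:X\to X_0$, with $X_0$ a quasiseparated algebraic space of finite type over $\zz$ (Tag 07SU).
\ee
\end{reminder}

\begin{lemma}\label{L5.2}
There is an \'etale morphism $j:U\to X$, with $U$ affine, such that $\co_X\in\gen{j_*\co_U}r^{[-a,a]}$ for some integers $r$ and $a$.
\end{lemma}

\begin{proof}
The assertion is stable under affine base change, so by Reminder~\ref{R5.1}(iii) we may assume $X$ noetherian. The $W$ of Reminder~\ref{R1.2}(iv) is then an algebraic space with a finite surjection from an affine scheme. It is therefore affine \cite[Tag~07VP]{SP}.

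Lemma~\ref{L1.4} builds $\co_X$ from finitely many $w_*e_{W'}$. A \v Cech resolution builds each $e_{W'}$ from finitely many $e_{W''}$, with $W''\subset W$ open and affine. Let $U$ be the disjoint union of all the $W''$ that occur.
\end{proof}

We fix such a $j:U\to X$.

\begin{lemma}\label{L5.3}
Let $K$ be either a perfect complex or the object $j_*\co_U$. Then $\Hom(K,\ct^{\leq-m})=0$ for $m\gg0$.
\end{lemma}

\begin{proof}
First we check that $j^*K$ is quasi-isomorphic to a bounded complex of projective $\co(U)$-modules. This is clear if $K$ is perfect. If $K=j_*\co_U$ then $j^*K=\RG(U\times_XU,\co)$, and $U\times_XU$ is a quasicompact, separated scheme, \'etale over $U$. The terms of a \v Cech complex are \'etale $\co(U)$-algebras. As modules they are flat and countably presented, hence of projective dimension at most one \cite{Laz}.

For any $M\in\ct$, tensoring the conclusion of Lemma~\ref{L5.2} with $M$ gives $M\in\gen{j_*j^*M}r^{[-a,a]}$. Furthermore
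\[
\Hom(K,\Sigma^{-i}j_*j^*M)=\Hom(j^*K,\Sigma^{-i}j^*M).
\]
If $m$ is large enough this vanishes for all $|i|\leq a$ and all $M\in\ct^{\leq-m}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TC}]
Any two compact generators are finitely built from each other, so the choice of $P$ does not matter. Call a class $\cm\subset\ct$ \emph{uniformly approximated} if for each $m$ there is an $A$ such that every $F\in\cm$ has a triangle as in the theorem. We must prove this of $\ct^{\leq0}$.

\emph{Step 1. If $\cm_1$ and $\cm_2$ are uniformly approximated, then so is $\cm_1\star\cm_2$.} Given $m$, choose an integer $A_2$ that works for $\cm_2$ and $m$. By Lemma~\ref{L5.3} there is an $m'\geq m$ with
\[
\Hom\big(\ogen P{A_2}^{[-A_2,A_2]},\ \ct^{\leq-m'}\big)=0 .
\]
Then choose an integer $A_1$ that works for $\cm_1$ and $m'$.

Let $F_1\to F\to F_2$ be a triangle with $F_i\in\cm_i$, and let $E_i\to F_i\to D_i$ be the resulting approximations. The composite $E_2\to F_2\to\Sigma F_1\to\Sigma D_1$ vanishes, so $E_2\to\Sigma F_1$ lifts to $\Sigma E_1$. The $3\times3$ lemma produces a triangle $E\to F\to D$, with $E$ an extension of $E_2$ by $E_1$ and $D$ an extension of $D_2$ by $D_1$. Thus $A=A_1+A_2$ works.

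\emph{Step 2. The theorem holds if $X$ is of finite type over $\zz$.} By Theorem~\ref{T4.2} and Reminder~\ref{R1.1}(i), there are $G\in\dcoh(X)$ and integers $M,N$ with $\ct^{\leq0}\subset\ogen GN^{(-\infty,M]}$. A direct summand of an object $Y$ is the homotopy colimit of an idempotent, hence is the cone of an endomorphism of $\bigoplus_{\mathbb N}Y$. Therefore
\[
\ct^{\leq0}\subset\Coprod_{2N}\big(G(-\infty,M]\big).
\]
By Step~1 it suffices to treat $\Coprod_1(G(-\infty,M])$. Given $m$, choose a perfect $P'\to G$ with cone in $\ct^{\leq-m-M}$. All but finitely many of the $\Sigma^{-i}G$, with $i\leq M$, already lie in $\ct^{\leq-m}$, and we approximate those by $0$. We approximate the others by $\Sigma^{-i}P'$. These finitely many perfect complexes lie in a single $\gen PA^{[-A,A]}$. Now take coproducts.

\emph{Step 3. The general case.} Here we argue as in \cite[Lemma~4.5]{N18}. Take $g:X\to X_0$ as in Reminder~\ref{R5.1}(iii), and let $P_0$ be a compact generator on $X_0$. Since $g_*$ is conservative, we may take $P=g^*P_0$.

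Let $F\in\ct^{\leq0}$. Step~2 gives a map $E_0\to g_*F$ with cone in $\Dqc(X_0)^{\leq-1}$, where $E_0\in\ogen{P_0}A^{[-A,A]}$ and $A$ is independent of $F$. In the composite
\[
g^*E_0\la g^*g_*F\la F
\]
the first map has its cone in $\ct^{\leq-1}$. So does the second, which is a map in $\ct^{\leq0}$ and is surjective on $\mathscr H^0$ because $g$ is affine. The octahedral axiom now gives the theorem for $m=1$. Iterating, as in \cite[Corollary~2.2]{N18}, gives for each $m$ a triangle with $E\in\ogen P{mA}^{[1-m-A,A]}$ and $D\in\ct^{\leq-m}$.

The other requirements for approximability are that $P$ be bounded above and that $\Hom(P,\ct^{\leq-m})=0$ for $m\gg0$. The first is clear, and the second is Lemma~\ref{L5.3}.
\end{proof}

\begin{prop}\label{P5.4}
There are a perfect complex $P$ and an integer $N$ with $j_*\co_U\in\ogen PN$.
\end{prop}

\begin{proof}
The object $j_*\co_U$ is bounded above, so some shift $F$ of it lies in $\ct^{\leq0}$. By Lemma~\ref{L5.3} we can choose $m$ with $\Hom(F,\ct^{\leq-m})=0$. In the triangle $E\to F\to D$ of Theorem~\ref{TC} the second map then vanishes, and $F$ is a direct summand of $E$.
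\end{proof}

\section{The proof of Theorem~\ref{TA}}

\begin{reminder}\label{R6.1}
A ring $R$ has finite weak global dimension if and only if $\dperf(R)=\gen Rn$ for some $n$; see Hovey and Lockridge \cite{HL}.

If $R\to R'$ is \'etale, the weak global dimension of $R'$ is at most that of $R$. This is because an $R'$-module $M$ is a direct summand of $M\otimes_RR'$. If the map is also faithfully flat, base change for Tor shows that the two dimensions agree.
\end{reminder}

\begin{proof}[Proof of Theorem~\ref{TA}]
Suppose $R$ has finite weak global dimension, and let $j:U\to X$ be as in Lemma~\ref{L5.2}. An affine \'etale cover of $U\times_X\Spec R$ is \'etale over $\Spec R$, and is \'etale and surjective over $U$. By Reminder~\ref{R6.1} we have $\dperf(U)=\gen{\co_U}n$ for some $n$.

Let $F$ be perfect on $X$. Lemma~\ref{L5.2} and Proposition~\ref{P5.4} give
\[
F\ \in\ \gen{j_*j^*F}r\ \subset\ \gen{j_*\co_U}{rn}\ \subset\ \ogen P{rnN},
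\]
where $P$, $r$, $n$ and $N$ do not depend on $F$. Reminder~\ref{R1.1}(ii), applied to the compact objects, yields $\dperf(X)=\gen P{rnN}$.

Conversely, suppose $\dperf(X)=\gen PN$, and write $q:\Spec R\to X$ for the cover. Let $F$ be a perfect complex over $R$. The morphism $q$ is separated and \'etale, so its diagonal is open and closed. By base change $F$ is a direct summand of $q^*q_*F$.

In the stable $\infty$-category underlying $\Dqc(X)$, the object $q_*F$ is a filtered colimit of perfect complexes. As $F$ is compact, it is a direct summand of $q^*F'$ for some perfect $F'$ on $X$. Thus $\dperf(R)=\gen{q^*P}N$. Since $q^*P$ is finitely built from $R$, Reminder~\ref{R6.1} finishes the proof.
\end{proof}

\section{The proof of Theorem~\ref{TB}}

The implication (iii)$\Rightarrow$(i) is Lemma~\ref{L1.8}. We take the other two in turn.

\begin{proof}[Proof that {\rm(ii)} implies {\rm(iii)}]
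Apply Section~\ref{S5} to the algebraic space $S$, obtaining $j:U\to S$. Let $p:X\to S$ be the structure map, and let $j':X'\to X$ be the base change of $j$. The stack $X'$ is of finite type over the ring $\co(U)$, so it is good by Theorem~\ref{T4.2}. We have $j'_*\co_{X'}=p^*j_*\co_U$. Pulling back Lemma~\ref{L5.2} and Proposition~\ref{P5.4}, we obtain
\[
\co_X\in\gen{j'_*\co_{X'}}r,\qquad j'_*\co_{X'}\in\ogen PN
\]
with $P$ perfect on $X$.

Let $G$ be a coherent sheaf on $X'$. As $j'$ is separated and \'etale, $G$ is a direct summand of the pullback of its ordinary direct image. By Reminder~\ref{R1.2}(ii) it is then a direct summand of $j'^*G'$, for some coherent sheaf $G'$ on $X$. Hence $j'_*G$ is a direct summand of
\[
G'\otimes j'_*\co_{X'}\ \in\ \ogen{G'\otimes P}N,
\]
and is controlled. Lemma~\ref{L1.7} gives $j'_*\co_{X'}\in\ci(X)$, and therefore $\co_X\in\ci(X)$.
\end{proof}

\begin{proof}[Proof that {\rm(i)} implies {\rm(ii)}]
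Suppose that $\dcoh(X)=\gen GN$, and that some point $\Spec L\to X$, with $L$ algebraically closed, has a stabilizer $H$ of positive dimension. Being affine, $H$ contains a closed subgroup $H'$ isomorphic to $\mathbb G_m$ or $\mathbb G_a$. We have morphisms $b:BH\to X$ and $b':BH'\to X$. For a coherent sheaf $E$ on $X$ write $E_x$ for its ordinary fiber at our point. It is a representation of $H$, and its restriction to $H'$ is $\mathscr H^0(b'^*E)$.

\emph{Every finite-dimensional representation $V$ of $H$ is a quotient of some $E_x$.} Indeed, the residual gerbe of the point is quasiaffine over $X$ by \cite[Theorem~B.2]{Ryd}. The stack $BH$ is obtained from this gerbe by extending its residue field to $L$. Thus $b$ is quasiaffine, and the underived counit of adjunction is a surjection onto $V$. Now use Reminder~\ref{R1.2}(ii).

\emph{The representations $E_x$ satisfy a uniform bound.} By Reminder~\ref{R1.1}(i) there is an integer $M$ such that every coherent sheaf $E$ lies in $\gen GN^{(-\infty,M]}$. The complex $b'^*G$ is bounded above and has coherent cohomology. So
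\[
V_0=\bigoplus_{i\geq-M}\mathscr H^i(b'^*G)
\]
is a finite-dimensional representation of $H'$. Apply the cohomological functor $\mathscr H^0(b'^*-)$ to the triangles that build $E$. We find that $E_x$ has a filtration of length $N$ by $H'$-subrepresentations, each quotient being a subquotient of a sum of copies of $V_0$.

This last property passes to subquotients. By the first claim it holds for the restriction to $H'$ of every finite-dimensional representation of $H$. Since $\co(H)\to\co(H')$ is surjective, it holds for every finite-dimensional subrepresentation of $\co(H')$.

If $H'=\mathbb G_m$, this says that every weight occurs in $V_0$, which is absurd. If $H'=\mathbb G_a$, put $n=N\dim V_0$. Representations of $\mathbb G_a$ are unipotent, so the element
\[
([g_1]-1)\cdots([g_n]-1)
\]
of the group algebra of $(L,+)$ must annihilate $\co(H')=L[t]$, for all $g_1,\dots,g_n\in L$. But this group algebra acts faithfully on $L[t]$, because polynomials take arbitrary values on finite sets. And the displayed element is nonzero whenever the $2^n$ subset sums of the $g_i$ are distinct, which can be arranged since $L$ is infinite. This contradiction completes the proof.
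\end{proof}

\begin{thebibliography}{99}

\bibitem{Aoki} K.~Aoki, \emph{Quasiexcellence implies strong generation}, J. Reine Angew. Math. \textbf{780} (2021), 133--138.

\bibitem{BF} P.~Balmer and G.~Favi, \emph{Generalized tensor idempotents and the telescope conjecture}, Proc. Lond. Math. Soc. \textbf{102} (2011), 1161--1185.

\bibitem{Bei} A.~A. Beilinson, \emph{Coherent sheaves on $\pp^n$ and problems of linear algebra}, Funct. Anal. Appl. \textbf{12} (1978), 214--216.

\bibitem{BV} A.~I. Bondal and M.~Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. \textbf{3} (2003), 1--36.

\bibitem{DLM} T.~De Deyn, P.~Lank and K.~Manali Rahul, \emph{Descending strong generation in algebraic geometry}, preprint, 2025.

\bibitem{ELS} A.~Elagin, V.~A. Lunts and O.~M. Schn\"urer, \emph{Smoothness of derived categories of algebras}, arXiv:1810.07626.

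\bibitem{HR17} J.~Hall and D.~Rydh, \emph{Perfect complexes on algebraic stacks}, Compos. Math. \textbf{153} (2017), 2318--2367.

\bibitem{HR18} J.~Hall and D.~Rydh, \emph{Addendum to ``\'Etale d\'evissage, descent and pushouts of stacks''}, J. Algebra \textbf{498} (2018), 398--412.

\bibitem{HL} M.~Hovey and K.~Lockridge, \emph{The ghost and weak dimensions of rings and ring spectra}, Israel J. Math. \textbf{182} (2011), 31--46.

\bibitem{Jat} V.~B. Jatoba, \emph{Strong generators in $\dperf(X)$ for schemes with a separator}, Proc. Amer. Math. Soc. \textbf{149} (2021), 1957--1971.

\bibitem{La1} P.~Lank, \emph{Perfect generation for regular algebraic stacks}, arXiv:2601.04053.

\bibitem{La2} P.~Lank, \emph{Gluing weak approximability along recollements}, arXiv:2610.22161.

\bibitem{LP} P.~Lank and F.~Peng, \emph{Remarks on diagonal dimension for algebraic stacks}, arXiv:2605.13416.

\bibitem{LMB} G.~Laumon and L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

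\bibitem{Laz} D.~Lazard, \emph{Autour de la platitude}, Bull. Soc. Math. France \textbf{97} (1969), 81--128.

\bibitem{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{N18} A.~Neeman, \emph{Triangulated categories with a single compact generator, and two Brown representability theorems}, arXiv:1804.02240. Numbers refer to the version containing both theorems.

\bibitem{N21} A.~Neeman, \emph{Strong generators in $\dperf(X)$ and $\dcoh(X)$}, Ann. of Math. (2) \textbf{193} (2021), 689--732.

\bibitem{N24} A.~Neeman, \emph{Bounded $t$-structures on the category of perfect complexes}, Acta Math. \textbf{233} (2024), 239--284.

\bibitem{Rou} R.~Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory \textbf{1} (2008), 193--256.

\bibitem{Ryd} D.~Rydh, \emph{\'Etale d\'evissage, descent and pushouts of stacks}, J. Algebra \textbf{331} (2011), 194--223.

\bibitem{SP} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

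\bibitem{Ste} G.~Stevenson, \emph{Rouquier dimension versus global dimension}, J. Pure Appl. Algebra \textbf{229} (2025).

\end{thebibliography}

\end{document}
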